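\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The entropy functions of fibered faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

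\begin{abstract}
The Teichm\"uller polynomial of a fibered face is symmetric, and by work of Landry, Minsky and Taylor it is, up to simple factors, the Perron polynomial of a directed graph. We prove a converse. The entropy functions of fibered faces of hyperbolic $3$-manifolds, pulled back by integral linear maps, are exactly the entropy functions of labeled directed graphs with symmetric Perron polynomial. Each such Perron polynomial divides a specialization of the veering polynomial of a layered triangulation with the same entropy function.

As an application, we find all relations among the stretch factors of finitely many fibrations in one fibered cone. There are none beyond Fried's arithmetic condition and strict concavity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Thurston showed that the fibrations of a hyperbolic $3$-manifold $M$ fall into finitely many open cones in $H^1(M;\R)$, the cones over the fibered faces of the norm ball \cite{Thu86}. A fibered cone of dimension at least two contains infinitely many pseudo-Anosov monodromies. Fried proved that the logarithms of their stretch factors extend to one continuous function $\ent$ on the cone \cite{Fri82}. McMullen encoded this function in the Teichm\"uller polynomial, which is symmetric under inversion of its variables \cite{McM00}. Landry, Minsky and Taylor then expressed the polynomial through the veering triangulation $\tau$ obtained after drilling out singular orbits. Up to factors $1\pm g$ it is the veering polynomial $V_\tau$, and $V_\tau$ is the Perron polynomial of a directed graph, the flow graph of $\tau$ \cite{LMT}.

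In this paper we take up the inverse problem: \emph{which functions are the entropy functions of fibered faces?} By the results above, such a function must come from a directed graph with symmetric Perron polynomial. Flow graphs are very special, since they are built from veering tetrahedra and lie in branched surfaces, so one might expect further restrictions. Here is an informal account of what we find.

$\bullet$ First, there are no further restrictions. Every graph with symmetric Perron polynomial has the entropy function of a rational slice of a fibered cone, on the whole of its domain.

$\bullet$ Second, the manifold records the entire Perron polynomial of the graph, which appears as a factor of its specialized veering polynomial.

$\bullet$ Third, for finitely many classes the graph can be removed from the statement. Their stretch factors can be prescribed at will, subject to two classical conditions.

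\subsection{Fibered faces and symmetric graphs}
Let $G$ be a nontrivial free abelian group of finite rank, written multiplicatively, and let $G^\vee=\Hom(G,\R)$. Let $\mathbf F$ be a fibered face of an orientable hyperbolic $3$-manifold $M$ of finite volume, with open cone $\C_{\mathbf F}$. Suppose that $\pi\colon H_1(M;\Z)\to G$ is a homomorphism such that $\pi^*G^\vee$ meets $\C_{\mathbf F}$. We call the function $\ent\circ\pi^*$, with domain $(\pi^*)^{-1}\C_{\mathbf F}$, a \define{fibered entropy function}. When $\pi$ is onto, this is the restriction of $\ent$ to a rational subspace.

A \define{labeled graph} is a finite directed graph with edges labeled by elements of $G$. We identify it with its adjacency matrix $A$ over $\Z[G]$. Its \define{Perron polynomial} is $P_A=\det(I-A)$. Let $\C_A\subset G^\vee$ be the cone of classes that are positive on the label of every directed cycle. We call $A$ \define{expanding} if it is strongly connected and has more edges than vertices, and \define{admissible} if in addition $\C_A\neq\varnothing$.

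For $\xi\in G^\vee$, write $a\mapsto a[\xi]$ for the evaluation $g\mapsto e^{-\xi(g)}$. The \define{entropy function} of an admissible graph assigns to $\xi\in\C_A$ the unique $s=h_A(\xi)>0$ for which $A[s\xi]$ has spectral radius $1$. A polynomial is \define{symmetric} if the involution $g\mapsto g^{-1}$ multiplies it by a unit.

\begin{thm}[Symmetry is the only obstruction]\label{th:main}
For a function $h$ on an open cone in $G^\vee$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $h$ is a fibered entropy function,
\item $h=h_A$ for an admissible graph $A$ with $P_A$ symmetric, and
\item $h=h_A$ for an admissible graph $A$ such that $P_A[-\xi]=0$ whenever $h_A(\xi)=1$.
\end{enumerate}
\end{thm}

Equality of functions includes equality of their domains, so the cone is realized along with the function.

\subsection{Connection to the veering polynomial}
The next statement is a converse to the flow graph formula of \cite{LMT}.

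\begin{thm}[From graph to veering polynomial]\label{th:divides}
Let $A$ be an admissible graph with $P_A$ symmetric. Then there are a cusped hyperbolic $3$-manifold $M$, a layered veering triangulation $\tau$ of $M$, and a homomorphism $\pi\colon H_1(M;\Z)\to G$ such that
\[
h_A=\ent\circ\pi^*\qquad\text{and}\qquad P_A\ \big|\ \pi_*(V_\tau),
\]
where $\ent$ is the entropy function of the face determined by $\tau$. The image of $\pi$ is the subgroup generated by the labels of the cycles of $A$.
\end{thm}

\subsection{Prescribing stretch factors}
In Section~\ref{sec:interp} we build graphs through prescribed points, and obtain an answer that does not mention graphs.

\begin{thm}[Interpolation]\label{th:interp}
Let $\alpha_1,\dots,\alpha_m\in\Hom(G,\Z)$ be distinct primitive classes in an open half-space, and let $\lambda_1,\dots,\lambda_m>1$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
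\item there are a fibered face $\mathbf F$ of a hyperbolic $3$-manifold $M$ and a surjection $\pi\colon H_1(M;\Z)\to G$ such that each $\pi^*\alpha_i$ lies in $\C_{\mathbf F}$ and has stretch factor $\lambda_i$;
\item both of the following hold:
\begin{enumerate}[label=(\alph*)]
\item each $\lambda_i$ is an algebraic unit whose Galois conjugates other than $\lambda_i^{\pm1}$ have modulus strictly between $\lambda_i^{-1}$ and $\lambda_i$, and
\item $1/\log\lambda_i>\sum_{j\ne i}t_j/\log\lambda_j$ whenever $\alpha_i=\sum_{j\neq i}t_j\alpha_j$ with all $t_j\ge0$.
\end{enumerate}
\end{enumerate}
\end{thm}

Condition (a) is due to Fried \cite{Fri85}, and condition (b) is the strict concavity of Matsumoto and McMullen \cite{Mat87,McM00}. The point of the theorem is that different classes do not interact in any other way. For instance, although all the $\lambda_i$ are roots of specializations of one polynomial, the fields they generate can be chosen independently.

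\subsection{Earlier work and methods}
The realization theorems in the literature that we know of treat one number at a time. Lind realized Perron numbers by graphs \cite{Lin84}, and Thurston realized weak Perron numbers by interval maps and free group automorphisms \cite{Thu14}. For surfaces, Pankau and Liechti--Pankau realized powers of certain numbers satisfying (a) \cite{Pan,LP}, and Hillen--Loving--Wu treated end-periodic maps \cite{HLW}; see \cite{RZ} for a survey. Entropy functions of graphs in several variables have been studied in symbolic dynamics by Marcus--Tuncel and de Angelis \cite{MT91,dA95}.

Our proof has a geometric half and an algebraic half. In Section~\ref{sec:geom} we build a fibered manifold from a graph whose \emph{matrix} has a Hermitian symmetry. The surfaces are plumbed from annuli, as in Thurston's construction \cite{Thu88} and Hironaka's Coxeter mapping classes \cite{Hir}. The monodromies combine a rotation with a multitwist, as in Penner's examples \cite{Pen91}, and the way we recut flat cylinders resembles the staircase moves of Delecroix--Ulcigrai \cite{DU15}.

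The main step, in Sections~\ref{sec:null} and~\ref{sec:herm}, upgrades the symmetry of a determinant to the Hermitian symmetry of a nonnegative matrix. Lind's lattice argument, which we adapt in Section~\ref{sec:interp}, does not apply here, because $\Z[G]/(P_A)$ has infinite rank when $G$ has rank at least two. We use exact identities instead. The device of duplicating vertices with opposite signs is familiar from the work of Boyle--Handelman \cite{BH91}.

The results have two limitations. We do not control $b_1(M)$ or the quotient $\pi_*(V_\tau)/P_A$, both of which are large in our examples. Also, Theorem~\ref{th:main} reduces the topological question to one about graphs, and we do not characterize the entropy functions of graphs intrinsically.

\section{Background}\label{sec:background}
This section fixes notation, states the results we quote, and proves the easy direction of Theorem~\ref{th:main}.

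\subsection{Polynomials and matrices}
Let $\Lambda=\Z[G]$, and let $a\mapsto\bar a$ be the involution induced by $g\mapsto g^{-1}$. For a matrix $A$ over $\Lambda$ we set $A^*=\bar A^T$. The \define{labels} of $A$ are the elements of $G$ that occur in its entries. Inequalities and absolute values are taken coefficient by coefficient, so labeled graphs are the square matrices $A\ge0$. We write $J$ or $J_k$ for a square matrix of ones, $e_v$ for a standard basis column, and $\rho$ for spectral radius.

Given an ideal $\aaa\subset\Lambda$, we write $\equiv$ for congruence modulo $\aaa$. For a vector $r$, let $(r)$ be the ideal generated by $\aaa$ and the entries of $r$. We call $r$ \define{unimodular} if $(r)=\Lambda$. By Cramer's rule, if $Tr\equiv0$ with $T$ square and $r$ unimodular, then $\det T\in\aaa$.

\subsection{Entropy of graphs}
We use the following standard consequences of the Perron--Frobenius theorem. Let $A$ be expanding. If $\rho(A[\xi])\le1$ then $\xi\in\C_A$, since a simple cycle on which $\xi\le0$ is a proper subgraph of spectral radius at least $1$. For $\xi\in\C_A$, the function $s\mapsto\rho(A[s\xi])$ decreases strictly from $\rho(A[0])>1$ to $0$. Thus $h_A$ is well defined, real analytic and homogeneous of degree $-1$. It tends to infinity at $\partial\C_A$, because its level set $\{\xi:\rho(A[\xi])=1\}$ is closed in $G^\vee$. For integral $\alpha\in\C_A$, the smallest positive root of the specialization of $P_A$ at $\alpha$ is $e^{-h_A(\alpha)}$.

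\begin{lemma}[Continuation]\label{lem:cont}
Let $h_1,h_2$ be real analytic functions on open convex cones, each tending to infinity at the boundary of its cone. If they agree on a nonempty open set, then they have the same domain and are equal.
\end{lemma}

\begin{proof}
They agree on the intersection of the cones, which is connected. If the cones were different, one would contain a boundary point of the other, and there one function is finite while the other tends to infinity.
\end{proof}

\subsection{Fibered faces}
We quote four facts.
\begin{enumerate}[label=(F\arabic*)]
\item The fibered classes of $M$ are the integral points of the cones $\C_{\mathbf F}$, which are open, disjoint, rational and polyhedral \cite{Thu86}. Pseudo-Anosov mapping tori are hyperbolic \cite{Thu98}.
\item The function $\ent$ is real analytic and homogeneous of degree $-1$ on $\C_{\mathbf F}$, and tends to infinity at the boundary. Its reciprocal is strictly concave along segments not contained in a ray. The Teichm\"uller polynomial $\Theta_{\mathbf F}$ is symmetric, and the largest root of its specialization at an integral class $\alpha\in\C_{\mathbf F}$ is $e^{\ent(\alpha)}$. See \cite{Fri82,Mat87} and \cite[\S\S4--5]{McM00}.
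\item If all singularities of the monodromy are at punctures, then $\mathbf F$ has a layered veering triangulation $\tau$ \cite{Ago11,Gue16}. Its flow graph $\Phi$, labeled by $H_1(M)/\text{torsion}$, has Perron polynomial $V_\tau$, and the classes in $\C_{\mathbf F}$ are positive on the cycles of $\Phi$. The ratio $V_\tau/\Theta_{\mathbf F}$ is a product of a unit and factors $(1\pm g)^{\pm1}$, where $g$ is positive on $\C_{\mathbf F}$ \cite[\S\S4--7]{LMT}.
\item With one exception, every strongly connected component of $\Phi$ that contains an edge is a single cycle \cite[\S3]{AT24}.
\end{enumerate}

\begin{proposition}[From faces to graphs]\label{prop:easy}
Every fibered entropy function is $h_A$ for an admissible graph $A$ with $P_A$ symmetric.
\end{proposition}

\begin{proof}
Let $h=\ent\circ\pi^*$. Drill the singular orbits out of $M$, which does not change stretch factors. Let $\tau$ be the veering triangulation of the result, and let $A$ be the exceptional component of its flow graph, with labels pushed forward to $G$. The domain of $h$ lies in $\C_A$. By (F3) and (F4), $P_A$ differs from the image of the Teichm\"uller polynomial by a unit and factors $(1\pm g)^{\pm 1}$, so it is symmetric.

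At an integral class $\alpha$ in the domain of $h$, these factors specialize to polynomials with all roots on the unit circle. So by (F2), the smallest positive root of the specialization of $P_A$ is $e^{-h(\alpha)}<1$. Hence $A$ is not a single cycle, and $h_A(\alpha)=h(\alpha)$. Homogeneity, continuity and Lemma~\ref{lem:cont} finish the proof.
\end{proof}

\section{Hermitian graphs and their fibered manifolds}\label{sec:geom}
In this section we construct the manifolds. A \define{Hermitian graph} is a labeled graph $W$, with vertex set $V$, together with an element $c\in G$ such that
\begin{enumerate}[label=(H\arabic*)]
\item $W=\Gamma+c\,\Gamma^*$ for some matrix $\Gamma\ge0$,
\item $W$ is strongly connected, the labels of its cycles generate $G$, and it has at least two loops at each vertex, and
\item the cone $\U_W=\{\xi: 0<\xi(g)<\xi(c)\text{ for all labels $g$ of }W\}$ is nonempty.
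\end{enumerate}

\begin{proposition}[Hermitian graphs fiber]\label{prop:geom}
For each Hermitian graph there are a $3$-manifold $M$ and a surjection $\pi\colon H_1(M;\Z)\to G$ with the following properties.
\begin{enumerate}
\item For each primitive integral $\alpha\in\U_W$, the class $\pi^*\alpha$ is fibered.
\item Suppose also that $\lambda>1$ and that $\xi=(\log\lambda)\alpha$ satisfies $\rho(W[\xi])=1+c[\xi]$. Then the monodromy of $\pi^*\alpha$ is pseudo-Anosov with stretch factor $\lambda$. Moreover $M$ is hyperbolic, $\pi^*\U_W$ lies in a single cone $\C_{\mathbf F}$, and $\mathbf F$ has a layered veering triangulation $\tau$ of $M$.
\item In the situation of (2), let $\aaa=\bar\aaa$ be an ideal. If $Wy\equiv(1+c)y$ for a unimodular $y$, then $\pi_*(V_\tau)\in\aaa$.
\end{enumerate}
\end{proposition}

\subsection{Squares and blocks}
By (H1), the edges of $W$ come in pairs $d\ne\check d$. If $d$ runs from $v$ to $w$ with label $g_d$, then $\check d$ runs from $w$ to $v$ with label $c/g_d$. To each pair we assign an oriented square $Q_d=Q_{\check d}$. We give it two orientation preserving identifications with $[0,1]^2$, the \define{$d$-chart} and the \define{$\check d$-chart}, which differ by a quarter turn.

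For each vertex $v$, list the edges leaving $v$ as $d_1,\dots,d_m$. Let $C_v=(\R/m\Z)\times[0,1]$, and identify $[i-1,i]\times[0,1]$ with $Q_{d_i}$ by the $d_i$-chart. The segments $\{i\}\times[0,1]$ are the \define{rungs} of $C_v$. Let $\Delta(s,t)=(s+mt,t)$, a Dehn twist of $C_v$. The \define{block} $B_v$ is $C_v\times[0,1]$ with the segment $\{p\}\times[0,1]$ collapsed for each $p\in\partial C_v$. We parametrize its bottom by $p\mapsto(p,0)$ and its top by $p\mapsto(\Delta p,1)$. Thus the top and the bottom are each divided into $m$ squares.

Now take a copy $B(v,\gamma)$ of $B_v$ and a copy $P(d,\gamma)$ of $Q_d$ for each $\gamma\in G$. Using the $d_i$-chart both times, identify the $i$th bottom square of $B(v,\gamma)$ with $P(d_i,\gamma)$, and the $i$th top square with $P(\check d_i,\gamma g_{d_i})$. Every square is then on the bottom of one block and on the top of one block. Let $\wt M$ be the resulting complex with the corners of the squares removed.

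For $d$ running from $v$ to $w$, say that the sides of $P(d,\gamma)$ that are vertical in the $d$-chart have \define{type} $(v,\gamma)$, and that the other two have type $(w,\gamma g_d)$. All identifications of sides preserve type. So $G$ permutes the cells of $\wt M$ freely, and $\wt M$ is a regular cover of $M=\wt M/G$. It is connected by (H2), because $B(v,\gamma)$ is adjacent to $B(w,\gamma g_d)$. This defines the surjection $\pi$. No class $\alpha$ has been used so far.

\subsection{Layers}
Fix a primitive integral $\alpha\in\U_W$, and put $N=\alpha(c)$ and $|d|=\alpha(g_d)$. Then $0<|d|<N$ and $|\check d|=N-|d|$. The cover $\wt M/\ker\alpha$ has blocks $B(v,n)$ and squares $P(d,n)$ indexed by $n\in\Z$.

Define an oriented surface $Y$ as follows. For $j\in\Z/N$ take a copy $Q(d,j)$ of $Q_d$, with the convention $Q(d,j)=Q(\check d,j+|d|)$. For each $v$ and $j$, glue the squares $Q(d_1,j),\dots,Q(d_m,j)$ to form a copy $C(v,j)$ of $C_v$. Then remove the corners. Every square lies in two of these cylinders, and every side is a rung of one. Since $|d|\not\equiv0\pmod N$, the cylinders $C(v,j)$ with $j$ fixed have disjoint embedded interiors. Let $\Delta_0$ be the product of the twists $\Delta$ in the cylinders $C(v,0)$, and let $\sigma\colon Y\to Y$ be the shift $j\mapsto j+1$.

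For $t\in\Z$, the \define{layer} $Y_t$ consists of the squares $P(d,n)$ with $t\le n$ and $n+|d|<t+N$. Sending $P(d,n)$ to $Q(d,n\bmod N)$ is a bijection onto the squares of $Y$, so we regard $Y_t$ as a copy of $Y$. In passing from $Y_t$ to $Y_{t+1}$, each $P(d,t)$ is replaced by $P(\check d,t+|d|)$. In other words, the blocks $B(v,t)$ are stacked on the cylinders $C(v,t)$.

The sides of squares are identified in this stack exactly as in $\wt M/\ker\alpha$. Indeed, a side of type $(v,n)$ appears as a rung on top of $B(v,n-N)$, lies in the collapsed boundary of each intervening block that it meets, and disappears under $B(v,n)$. Each point of $Y$ is interior to some cylinder, and so is covered by a block within any $N$ consecutive steps. Just as for a layered triangulation, it follows that $\wt M/\ker\alpha\cong Y\times\R$. In particular $Y$ is connected. The deck transformation takes $Y_0$ to $Y_1$ by $\sigma$, and moving down through the blocks takes $Y_1$ to $Y_0$ by $\Delta_0$. Hence $M$ is the mapping torus of $\Delta_0\sigma$, with fibered class $\pi^*\alpha$. This proves (1).

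\subsection{Flat structures}
Now assume the hypothesis of (2). By (H1) we have $W[-\xi]=\lambda^NW[\xi]^T$. So there are positive vectors $a,b$ with $W[\xi]a=(1+\lambda^{-N})a$ and $W[-\xi]b=(1+\lambda^N)b$. Put
\[
z(v,n)=(\lambda^{-n}a_v,\ \lambda^nb_v)\in\R^2 .
\]
If $d_i$ ends at $w_i$, the two eigenvector equations together say that
\begin{equation}\label{eq:rec}
z(v,n)+z(v,n+N)=\sum_{i=1}^mz(w_i,n+|d_i|).
\end{equation}

\begin{lemma}[Slopes increase]\label{lem:slopes}
If $d$ runs from $v$ to $w$, then $z(w,n+|d|)$ has larger slope than $z(v,n)$.
\end{lemma}

\begin{proof}
By (H2) there is a loop $d'\neq d$ at $v$. Then $(1+\lambda^{-N})a_v\ge\lambda^{-|d|}a_w+\lambda^{-|d'|}a_v$, and since $|d'|<N$ we get $\lambda^{-|d|}a_w<a_v$. Similarly there is a loop $d''\ne\check d$ at $w$, and $(1+\lambda^N)b_w\ge\lambda^{N-|d|}b_v+\lambda^{|d''|}b_w$. Since $|d''|>0$ we get $\lambda^{|d|}b_w>b_v$.
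\end{proof}

Define a flat structure $q_t$ on $Y$ by giving the rungs of $C(v,j)$ the vector $\pm z(v,n)$, where $n\equiv j\pmod N$ and $t\le n<t+N$. By Lemma~\ref{lem:slopes}, the two vectors assigned to a square are independent. They make it an oriented parallelogram, well defined up to a half turn. So $q_t$ is a half-translation structure with all its singularities at the punctures. The shift $\sigma\colon(Y,q_0)\to(Y,q_1)$ is affine with derivative $\pm\diag(\lambda^{-1},\lambda)$.

\begin{lemma}[Recutting]\label{lem:recut}
There is an isometry $\psi\colon(Y,q_1)\to(Y,q_0)$ with derivative $\pm I$ that is isotopic to $\Delta_0$.
\end{lemma}

\begin{proof}
The two structures agree outside the cylinders $C(v,0)$. Fix $v$, and put $z=z(v,0)$, $z'=z(v,N)$ and $z_i=z(w_i,|d_i|)$. Lemma~\ref{lem:slopes}, applied to $d_i$ and to $\check d_i$, shows that the slope of each $z_i$ lies strictly between those of $z$ and $z'$. Let $\ell\colon\R\to\R^2$ be a polygonal path that runs periodically through $z_1,\dots,z_m$, one per unit interval. By \eqref{eq:rec} we have $\ell(s+m)=\ell(s)+z+z'$.

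The universal cover $\R\times[0,1]$ of $C(v,0)$ develops into the plane by
\[
\beta(s,t)=\ell(s)-tz\quad\text{for }q_0,\qquad\beta'(s,t)=\ell(s)+tz'\quad\text{for }q_1 .
\]
Both maps are orientation preserving embeddings, by the slope inequalities. They satisfy $\beta'(s,0)=\beta(s,0)$ and $\beta'(s,1)=\beta(s+m,1)$, so they have the same image, namely the strip between $\ell$ and $\ell-z$. Thus $\beta^{-1}\beta'$ descends to an isometry of $C(v,0)$ from $q_1$ to $q_0$. It is the identity on the boundary and is isotopic to $\Delta$ relative to the boundary. Let $\psi$ be given by these maps on the cylinders and by the identity elsewhere.
\end{proof}

The monodromy is therefore isotopic to the affine automorphism $\psi\sigma$ of $(Y,q_0)$, which is pseudo-Anosov with stretch factor $\lambda$. By (F1) and (F3), $M$ is hyperbolic and has a layered veering triangulation for this fibration. If two rational points of $\pi^*\U_W$ were in different fibered cones, the segment between them would contain a rational point on the boundary of a fibered cone, contrary to (1). Since $\U_W$ is the convex hull of its rational points, (2) follows.

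\subsection{Weights on the veering triangulation}
It remains to prove (3). The idea is to regard $y$ as a twisted cohomology class; compare \cite{Par}.

Use the isometries of Lemma~\ref{lem:recut} to identify the preimages of all the layers in $\wt M$ with one flat surface $\wt Y$. Then $G$ acts on $\wt Y$ by affine maps. By Gu\'eritaud's construction \cite{Gue16}, recalled in \cite[\S7.1]{LMT}, the edges and faces of the lift of $\tau$ to $\wt M$ project equivariantly to saddle connections and Euclidean triangles in $\wt Y$. Some of these triangles form a triangulation of $\wt Y$. The widest edge of a face is either always its bottom edge or always its top edge.

Pass to the double cover of $\wt Y$ on which the horizontal foliation is oriented, and fill in the punctures. Fix a layer, orient the sides of its squares to point to the right, and give a side of type $(v,\gamma)$ the weight $\gamma y_v\in\Lambda/\aaa$. Opposite sides of a square have equal weights, so we obtain a cohomology class relative to the punctures. This class does not depend on the layer. Indeed, in a recut cylinder a new rung is homologous to a boundary circle minus an old rung, and the weights obey the same relation because $Wy\equiv(1+c)y$.

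Evaluating this class on a rightward lift gives each saddle connection of $\wt Y$ a weight. The two lifts give the same answer, and translating by $\gamma$ multiplies the weight by $\gamma$. In each face of $\tau$, the weight of the widest edge is the sum of the other two. Negating the weights of the left veering edges exchanges the top and bottom forms of this relation \cite[\S7.1]{LMT}. So we obtain a solution of the face relations of \cite[\S3.1]{LMT}, and hence of the tetrahedron relations. That is, we have a null vector modulo $\aaa$ of a square matrix with determinant $\pi_*(V_\tau)$. This vector is unimodular, since $y$ is unimodular and every side of a square is homologous to a sum of edges of $\tau$. Hence $\pi_*(V_\tau)\in\aaa$, and Proposition~\ref{prop:geom} is proved.\qed

\section{Null vectors of labeled graphs}\label{sec:null}
In this section we improve a given graph in two ways: we make its coefficients large, and we make its null vectors unimodular.

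Here and in Section~\ref{sec:herm}, fix a nonempty compact set $\ZZ\subset G^\vee$ and an ideal $\aaa=\bar\aaa$ whose elements satisfy $a[\xi]=0$ for all $\xi\in\ZZ$. Call $g\in G$ \define{positive} if $\xi(g)>0$ for all $\xi\in\ZZ$. A \define{$\ZZ$-graph} is an expanding graph $A$ whose cycle labels generate $G$, with $\rho(A[\xi])=1$ for all $\xi\in\ZZ$. Its cycles have positive labels, so by compactness all sufficiently long walks have positive labels. A \define{right null vector} of $A$ is a column $r$ with $Ar\equiv r$, and a \define{left null vector} is a row $l$ with $lA\equiv l$.

Choose a basis $t_1,\dots,t_b$ of $G$ and put
\[
\omega=2+\sum_i(t_i+t_i^{-1}).
\]
If $A\ge x\omega J$ for some $x\in G$, then $A$ is expanding and its cycle labels generate $G$. For each fixed $g$, the coefficient of $g$ in $\omega^m$ tends to infinity with $m$.

\subsection{Large coefficients}

\begin{lemma}[Supply]\label{lem:supply}
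Let $A$ be a $\ZZ$-graph and $Q$ any matrix over $\Lambda$ of the same size. Then there are $x\in G$ and a $\ZZ$-graph $A'\ge x(|Q|+\omega J)$ such that all labels of $A'$ are positive and $I-A'=f(A)(I-A)$ for a polynomial $f$ over $\Lambda$. In particular $x$ is positive, and every null vector of $A$ is a null vector of $A'$.
\end{lemma}

\begin{proof}
The labels of closed walks at the first vertex form a monoid that generates $G$ as a group. So any finite subset of $G$ has a translate inside this monoid. Joining the first vertex to and from the others by fixed walks, we find $x'\in G$ and $n\ge1$ with
\[
x'(|Q|+\omega J)\le n(I+A+\dots+A^{n-1}).
\]

Since $A$ is expanding, there are distinct first return walks $p_1,p_2$ at the first vertex. The walks $p_1p_2$ and $p_2p_1$ are distinct and have the same length and label. Take a closed walk through all the vertices and insert $j$ segments, each equal to $p_1p_2$ or $p_2p_1$. This gives $2^j$ closed walks with a common length $L$ and a common label $x''$. We may start them at any vertex, so $A^L\ge2^jx''I$. Choose $j$ so that $2^j\ge n^2$ and all walks of length at least $L$ have positive labels. Set
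\[
A'=A^L+nx''\sum_{i=0}^{n-1}(A^i-I),\qquad x=x'x''.
\]
The inequality, the positivity of the labels and the factorization are immediate. For $\xi\in\ZZ$, the positive eigenvector of $A[\xi]$ is fixed by $A'[\xi]$, so $\rho(A'[\xi])=1$.
\end{proof}

\subsection{Unimodular null vectors}
The columns of $\adj(I-A)$ are null vectors when $P_A\in\aaa$, but they need not be unimodular. The next lemma adds smaller and smaller minors to the ideal they generate. We regard a subgraph $S$ of $A$ as a matrix of the same size with $0\le S\le A$.

\begin{lemma}[Adding a minor]\label{lem:minor}
Let $A$ be a $\ZZ$-graph with null vectors $r$ and $l$. Let $S$ be a subgraph supported on a nonempty proper set $U$ of vertices, with $\det(I-S)\in(r)$. Then there is a $\ZZ$-graph $\hat A$ with null vectors $\hat r$ and $\hat l$ such that $(\hat l)=(l)$, and with a subgraph $\hat S$ supported on $|U|-1$ vertices such that $\det(I-\hat S)\in(\hat r)$.
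\end{lemma}

\begin{proof}
Let $E=A-S$. Some edge of $A$ runs from a vertex $v\in U$ to a vertex $v'\notin U$. It is an edge of $E$; let $g$ be its label. Choose a row $p$ with $pr\equiv\det(I-S)$. Apply Lemma~\ref{lem:supply} to $A$ twice, to obtain first $A_2\ge x_2(|e_{v'}p|+\omega J)$ and then $A_1\ge x_1(2EA_2+\omega J)$. Put
\[
Q=gx_2\,e_vp,\qquad d=gx_2\adj(I-S)e_v .
\]
Then $(I-S)d\equiv Qr$ and $EA_2\pm Q\ge x_2\omega EJ$. Define
\[
\hat A=\begin{pmatrix}A_1-2x_1EA_2&x_1E&x_1E\\ EA_2+Q&S&0\\ EA_2-Q&0&S\end{pmatrix},\qquad
\hat r=\begin{pmatrix}r\\ r+d\\ r-d\end{pmatrix},\qquad
\hat l=(l,\ x_1l,\ x_1l).
\]
Using $E+S=A$, and that $r$ and $l$ are null for $A$, $A_1$ and $A_2$, we find $\hat A\hat r\equiv\hat r$ and $\hat l\hat A\equiv\hat l$. For $\xi\in\ZZ$, the second computation applies equally to the positive left eigenvector of $A[\xi]$, and shows that $\rho(\hat A[\xi])=1$.

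The matrix $\hat A$ is nonnegative, and its first diagonal block is at least $x_1\omega J$. From any vertex of $A$ there is a walk that follows $S$ and ends with one edge of $E$. To any vertex there is a walk that starts with one edge of $E$ and then follows $S$. These walks join each vertex in the other two blocks to and from the first block. Hence $\hat A$ is a $\ZZ$-graph.

Finally, $(\hat r)$ contains $d_v$, which is a unit times $\det(I-\hat S)$, where $\hat S$ is $S$ with the vertex $v$ deleted. We regard $\hat S$ as a subgraph of the second block.
\end{proof}

\begin{proposition}\label{prop:unimod}
If some $\ZZ$-graph $A$ has $P_A\in\aaa$, then some $\ZZ$-graph has a unimodular right null vector and a unimodular left null vector.
\end{proposition}

\begin{proof}
The column $r=\adj(I-A)e_1$ is a right null vector. Its first entry is $\det(I-S)$, where $S$ is the subgraph spanned by the remaining vertices. Apply Lemma~\ref{lem:minor} until the subgraph is empty, when its determinant is $1$. The resulting $\ZZ$-graph has a unimodular right null vector, so its Perron polynomial lies in $\aaa$. Now repeat the procedure with the transpose of this graph, carrying along the unimodular vector in the role of $l$.
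\end{proof}

\section{From symmetric graphs to Hermitian graphs}\label{sec:herm}
We keep the notation of Section~\ref{sec:null}, and prove the following.

\begin{theorem}[Hermitian realization]\label{th:herm}
Suppose that some $\ZZ$-graph has Perron polynomial in $\aaa$. Then there are a Hermitian graph $(W,c)$ and a unimodular column $y$ such that $Wy\equiv(1+c)y$. Moreover, every $\xi\in\ZZ$ lies in $\U_W$ and satisfies $\rho(W[\xi])=1+c[\xi]$.
\end{theorem}

Here is an outline. Say that a matrix $T$ \define{annihilates} $y$ if $Ty\equiv0$ and $y^*T\equiv0$. Since $\aaa=\bar\aaa$, we then have $(T+cT^*)y\equiv0$ for every $c\in G$. So with $B=I-T$, the matrix $W=B+cB^*$ satisfies $Wy\equiv(1+c)y$. The difficulty is to make $W$ nonnegative.

We choose $y$ close to a right null vector on $\ZZ$ and close to the conjugate of a left null vector on $-\ZZ$. We then find two matrices that annihilate it. The first, $T_1$, begins with the identity matrix. The second, $\Xi$, has mostly negative coefficients. A long sum of translates of $\Xi$ gives $B$ a plateau of positive coefficients, which absorbs all negative terms except those beyond its far end. We choose $c$ so that these fall on the plateau of $cB^*$.

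\subsection{The vector}
By Proposition~\ref{prop:unimod} and Lemma~\ref{lem:supply}, there is a $\ZZ$-graph $A$ of some size $k$, with positive labels and unimodular null vectors $r$ and $l$, such that
\[
A\ge33\,x\omega J_k
\]
for some $x\in G$. Choose a row $p$ and a column $p'$ with $pr\equiv lp'\equiv1$, and let $s=l^*$. Choose $\zeta=\bar\zeta\in\Lambda$ with $\zeta J_k\ge A+I$, and put $\eta=4\zeta^2$. Note that $\zeta\ge1$.

We work with matrices of size $5k$, written as tensor products, and from now on $J=J_{5k}$. Consider the following columns in $\Z^5$:
\[
\one=(1,1,1,1,1)^T,\qquad\chi=(0,1,-1,0,0)^T,\qquad\chi'=(0,0,0,1,-1)^T .
\]
They are mutually orthogonal. Let $X=x^K$, where the large integer $K$ will be chosen last. Define
\[
\nu=X\one+\zeta\chi,\qquad y=r\otimes\bar\nu+s\otimes\nu+e_1\otimes\chi'.
\]
We also write $y=X^{-1}y_-+y_0+Xy_+$, where $y_-=r\otimes\one$, $y_+=s\otimes\one$, and $y_0$ does not involve $X$. Let $\delta=(1,0,0,0,0)^T$ and $\delta'=(-1,0,0,1,0)^T$. Then $(e_1\otimes\delta')^Ty=1$, so $y$ is unimodular.

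\subsection{Two annihilating matrices}
Let
\[
\phi=2\zeta\one-5X\chi,\qquad\Xi=(I-A)\otimes\phi\phi^T .
\]

\begin{lemma}[The plateau matrix]\label{lem:xi}
The matrix $\Xi$ annihilates $y$, and
\[
-\Xi\ \ge\ \eta\,(33\,x\omega-1-7X-7X^2)\,J .
\]
\end{lemma}

\begin{proof}
We have $\phi^T\nu=10\zeta X-10\zeta X=0$ and $\phi^T\chi'=0$. Together with $(I-A)r\equiv0$, this gives $\Xi y\equiv0$. Since $y^*=r^*\otimes\nu^T+l\otimes\bar\nu^T+(e_1\otimes\chi')^T$, the same identities and $l(I-A)\equiv0$ give $y^*\Xi\equiv0$. Next,
\[
-\Xi=\eta\,(A-I)\otimes J_5-10\zeta X\,(A-I)\otimes(\one\chi^T+\chi\one^T)+25X^2(A-I)\otimes\chi\chi^T .
\]
The first term is at least $\eta(33x\omega-1)J$. As $|A-I|\le\zeta J_k$ and $\zeta\le\zeta^2$, the other two are bounded in absolute value by $20\zeta^2XJ$ and $25\zeta^2X^2J$.
\end{proof}

Apply Lemma~\ref{lem:supply} to $A$ to obtain $A_0\ge5x_0\eta J_k$ with positive labels, and set
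\[
B_0=(A_0-5x_0\eta J_k)\otimes I_5+x_0\eta J,\qquad T_0=I-B_0 .
\]
Then $B_0\ge x_0\eta J$, the labels of $B_0$ are positive, $T_0y_-\equiv0$ and $y_+^*T_0\equiv0$.

\begin{lemma}[The initial matrix]\label{lem:initial}
There are matrices $D_1,\dots,D_6$, independent of $K$, such that $T_1=T_0+\sum_{j=1}^6X^jD_j$ annihilates $y$.
\end{lemma}

\begin{proof}
We have $(p\otimes\delta^T)y\equiv X^{-1}+X\,ps$ and $y^*(p'\otimes\delta)\equiv X^{-1}+X\,r^*p'$. So the row and column
\[
w=X\,p\otimes\delta^T-X^2(ps)\,(e_1\otimes\delta')^T,\qquad
w'=X\,p'\otimes\delta-X^2(r^*p')\,e_1\otimes\delta'
\]
satisfy $wy\equiv y^*w'\equiv1$. Put
\[
u=T_0(y_0+Xy_+),\qquad u'=(y_0^*+Xy_-^*)T_0,\qquad a=u'(y_0+Xy_+).
\]
Then $u\equiv T_0y$, $u'\equiv y^*T_0$ and $a\equiv y^*T_0y$. It follows that
\[
T_1=T_0-uw-w'u'+a\,w'w
\]
annihilates $y$. The three added terms are polynomials in $X$ of degree at most $6$ with no constant term.
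\end{proof}

\subsection{Positivity}
Choose $m\ge1$ with $|D_j|\le x_0\eta\,\omega^mJ$ for all $j$, and take $K\ge m$. Write $\langle i,j\rangle=x^i+x^{i+1}+\dots+x^j$. Define
\[
\theta=x_0\sum_{n=0}^{4K}x^n\omega^{\min(n,m)},\qquad B=I-T_1-\theta\,\Xi,\qquad c=x_0^2x^{8K},\qquad W=B+cB^* .
\]

\begin{lemma}[The plateaus meet]\label{lem:pos}
We have $W\ge2x_0\eta\,\omega^m\langle K,7K\rangle J$.
\end{lemma}

\begin{proof}
Since $\omega\ge1$, we have $\omega\cdot\omega^{\min(n-1,m)}\ge\omega^{\min(n,m)}$ and $\omega^{\min(n,m)}\le\omega^m$. Therefore
\begin{align*}
\theta\,(33x\omega-1)&\ge-x_0+32\,x_0\omega^m\langle K,4K\rangle,\\
\theta\,(7X+7X^2)&\le14\,x_0\omega^m\langle K,6K\rangle .
\end{align*}
Also $|T_1-T_0|\le x_0\eta\,\omega^m\langle K,6K\rangle J$. Now $B=B_0-(T_1-T_0)-\theta\Xi$ and $B_0\ge x_0\eta J$, so Lemma~\ref{lem:xi} gives
\[
B\ge x_0\eta\,\omega^m\big(32\langle K,4K\rangle-15\langle K,6K\rangle\big)J .
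\]
The elements $\eta$ and $\omega$ are fixed by the involution, so
\[
cB^*\ge x_0\eta\,\omega^m\big(32\langle4K,7K\rangle-15\langle2K,7K\rangle\big)J .
\]
Add the two inequalities. The coefficient of each $x^n$ with $K\le n\le7K$ is at least $32-30$, and no other power occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:herm}]
The matrix $I-B$ annihilates $y$, so $Wy\equiv(1+c)y$. Lemma~\ref{lem:pos} shows that $W\ge0$ and gives (H2).

For (H1), note that the coefficient of $g$ in $W_{vv'}$ is invariant under the involution $(v,v',g)\mapsto(v',v,c/g)$. At a fixed triple it is twice a coefficient of $B$, hence even. To form $\Gamma$, keep one triple from each pair and half the coefficient of each fixed triple.

Next we check that $\ZZ\subset\U_W$ for large $K$, which also gives (H3). It suffices to show that $0<\xi(g)<\xi(c)$ for all $\xi\in\ZZ$ and all labels $g$ of $B$. Each such label is $x^n$ times an element of a finite set independent of $K$, where $0\le n\le6K$. This gives the upper bound for large $K$. For the lower bound, the labels of $B_0$ are positive, and those of $T_1-T_0$ are positive for large $K$. Each label of $\theta\Xi$ is a label of $x_0\eta$ multiplied by labels of $x\omega$ and of $A$, and all of these are positive.

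Finally, let $\xi\in\ZZ$. The vector $r[\xi]$ is fixed by $A[\xi]$, and it is nonzero because $r$ is unimodular. So its entries are nonzero and have a common sign. As $K\to\infty$, the vector $(Xy)[\xi]$ converges to $r[\xi]\otimes\one$ uniformly on $\ZZ$. Thus for large $K$, one of $\pm y[\xi]$ is a positive eigenvector of $W[\xi]$, and its eigenvalue $1+c[\xi]$ is the spectral radius.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:divides}]
In Theorem~\ref{th:main}, the implication (i)$\Rightarrow$(ii) is Proposition~\ref{prop:easy}. The implication (ii)$\Rightarrow$(iii) holds because $P_A[\xi]=0$ when $h_A(\xi)=1$.

Let $A$ satisfy (iii), and let $G_0\le G$ be generated by its cycle labels. Let $a_v$ be the label of a walk from the first vertex to $v$. Conjugating $A$ by $\diag(a_v)$ puts all labels in $G_0$ and changes neither $P_A$ nor $h_A$. So we may assume $G=G_0$, and compose $\pi$ with the inclusion at the end.

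Let $\ZZ$ be a compact subset of the level set $\{h_A=1\}$ with nonempty relative interior. Then $A$ is a $\ZZ$-graph. For Theorem~\ref{th:main}, let $\aaa$ be the ideal of elements vanishing on $\ZZ\cup-\ZZ$. For Theorem~\ref{th:divides}, let $\aaa$ be generated by $P_A$. In both cases $\aaa=\bar\aaa$ and $P_A\in\aaa$.

Apply Theorem~\ref{th:herm} and then Proposition~\ref{prop:geom}. We obtain $M$, $\pi$ and $\tau$ with $\pi_*(V_\tau)\in\aaa$, and with $\ent(\pi^*\xi)=1$ for each $\xi\in\ZZ$ on a rational ray. By homogeneity and continuity, $\ent\circ\pi^*$ and $h_A$ agree on an open set. By Lemma~\ref{lem:cont} they are equal.
\end{proof}

\section{Prescribing stretch factors}\label{sec:interp}
In this section we prove Theorem~\ref{th:interp}.

The necessity of the conditions is known. A lift of a pseudo-Anosov map to the orientation cover of its foliations acts on homology with the stretch factor as a simple eigenvalue, strictly larger in modulus than all the others \cite[Theorem 5.3]{McM03}. The characteristic polynomial is monic and reciprocal, which gives (a). Condition (b) follows from (F2), since $\pi^*$ is injective and no two $\alpha_i$ are proportional.

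Now assume (a) and (b). Put $\xi_i=(\log\lambda_i)\alpha_i$ and $\ZZ=\{\xi_1,\dots,\xi_m\}$, and let $\aaa$ be the ideal of elements vanishing on $\ZZ\cup-\ZZ$. By Theorem~\ref{th:herm} and Proposition~\ref{prop:geom}, it suffices to find a $\ZZ$-graph with Perron polynomial in $\aaa$. We will find one with two vertices.

\subsection{Places and directions}
Since the $\lambda_i$ are units, $R=\Lambda/\aaa$ embeds in a finite product of rings of integers. So it is a lattice in $R_\R=R\otimes\R$, on which we fix a norm. The homomorphisms $R\to\mathbb C$, which we call \define{places}, are given by $g\mapsto\mu^{-\alpha_i(g)}$, where $\mu$ is a conjugate of $\lambda_i$ or of $\lambda_i^{-1}$. Distinct pairs $(i,\mu)$ give distinct places, because the $\alpha_i$ are primitive and pairwise nonproportional and no $\mu$ is a root of unity. The algebra $R_\R$ is a product of copies of $\R$ and $\mathbb C$, one for each place up to complex conjugation.

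Call $(i,\lambda_i)$ a \define{main place}; it is evaluation at $\xi_i$. By (a), every other place $(i,\mu)$ has $|\mu|<\lambda_i$.

\begin{lemma}\label{lem:dir}
For each $i$ there is $x_i\in G$ with $0<\xi_i(x_i)<\xi_j(x_i)$ for all $j\neq i$.
\end{lemma}

\begin{proof}
Condition (b) says that $\xi_i$ lies outside the closed convex set of sums $\sum_{j\ne i}t_j\xi_j$ with $t_j\ge0$ and $\sum t_j\ge1$. By separation there is $x\in G\otimes\R$ with $\xi_j(x)\ge0$ and $\xi_j(x)>\xi_i(x)$ for all $j\ne i$. If $\xi_i(x)\le0$, add a nonnegative multiple of a vector on which all the $\xi_j$ are positive, until $\xi_i(x)=0$. The other $\xi_j(x)$ are then positive, and adding slightly more gives the required inequalities. Finally, perturb $x$ to be rational and clear denominators.
\end{proof}

\subsection{A lattice cone}
Let $\Omega\subset G$ be a finite set that contains the labels of $\omega$ and spans $R$ over $\Z$. For $y=(y_1,y_2)^T\in R_\R^2$, let $\K(y)$ be the convex cone spanned by the \define{generators} $gy_j$, where $g\in\Omega$ and $j=1,2$.

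Let $e\in R_\R$ equal $1$ at the main places and $0$ at the others. For $y=(1,2e-1)^T$ the generators span $R_\R$, and their sum is $e_0=2e\sum_{g\in\Omega}g$. So $e_0$ is interior to $\K(y)$. This persists when we perturb $y_2$ to a nearby rational point. After clearing denominators, we obtain $y\in R^2$ such that $y_1$ is a positive integer, $y_2$ is positive at the main places, and $e_0$ is interior to $\K=\K(y)$. The element $e_0$ is positive at the main places and zero at the others. The generators span the $G$-invariant lattice $\bbb=y_1R+y_2R$.

\begin{lemma}[Rounding]\label{lem:round}
There is a constant $\kappa$ with the following property. Let $U\subset G$ be finite and connected in the Cayley graph of the basis $t_1,\dots,t_b$. Suppose that $a=\sum_{u\in U}ub_u$ lies in $\bbb$, where the $\kappa$-ball about each $b_u\in R_\R$ lies in $\K$. Then $a=\sum_{u\in U}ub'_u$, where each $b'_u$ is a combination of all the generators with positive integer coefficients.
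\end{lemma}

\begin{proof}
Choose a rooted spanning tree of $U$ and work from the leaves to the root. At each $u$ other than the root, replace the current value of $b_u$ by a nearest point $b_u'$ of $\bbb$. Preserve the sum by adding the difference, multiplied by the appropriate $t_i^{\pm1}$, to the value at the parent of $u$. The differences are uniformly bounded and each vertex has at most $2b$ children. So each value moves by a bounded amount. The final value at the root lies in $\bbb$ because $a$ does.

It remains to treat one lattice point $b'$ lying far inside $\K$. Let $\Sigma$ be the sum of the generators. Choose $n_0$ so that each point of $\bbb$ whose norm is at most the sum of the norms of the generators is an integer combination of them with coefficients of modulus less than $n_0$. If $\kappa$ is large, then $b'-n_0\Sigma\in\K$. Write this point as a nonnegative real combination of the generators, and round the coefficients down. The remainder is a lattice point of the kind just described, and adding back $n_0\Sigma$ makes all coefficients positive.
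\end{proof}

\subsection{Building the graph}
Choose $L>0$ so that the $\kappa$-ball about $Le_0$ lies in $\K$. For each $i$, fix a path from $1$ to $x_i$ in the Cayley graph. Given $u_0\in G$ and $n\ge1$, let $U$ be the union over all $i$ of the translates of the $i$th path by $u_0x_i^j$, for $0\le j<n$. This set is connected and contains the points $u_i=u_0x_i^n$. The $x_i$ are positive, so summing a geometric series bounds $\sum_{u\in U}u[\xi_j]$ by a constant multiple of $u_0[\xi_j]$, independently of $n$. Fix $u_0$ to be a power of $x_1$ so high that, for all $n$, the element $Le_0\sum_{u\in U}u$ is less than half of both $y_1$ and $y_2$ at each main place.

Let $a$ be $y_1$ or $y_2$. We look for real numbers $s_1,\dots,s_m$ such that
\[
e_0\sum_is_iu_i=a-Le_0\sum_{u\in U}u
\]
holds at the main places. There the right side stays in a compact subset of $(0,\infty)$. By Lemma~\ref{lem:dir}, the matrix with entries $u_i[\xi_j]/u_i[\xi_i]$ tends to the identity as $n\to\infty$. So for large $n$ there is a solution, with $s_i$ positive and comparable to $\lambda_i^{n\alpha_i(x_i)}$.

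Let $a_i\in R_\R$ agree with $a$ at the places $(i,\mu)$ with $\mu\ne\lambda_i$, and vanish at all other places. Since $|\mu|<\lambda_i$ at these places, $\|u_i^{-1}a_i\|=o(s_i)$. Thus $s_ie_0+u_i^{-1}a_i\in\K$ for large $n$. Checking one place at a time, we see that
\[
a=\sum_{u\in U}u\cdot Le_0+\sum_{i=1}^mu_i\,(s_ie_0+u_i^{-1}a_i).
\]
This is an expression to which Lemma~\ref{lem:round} applies.

Doing this for $a=y_1$ and $a=y_2$ gives a $2\times2$ matrix $A\ge0$ with $Ay\equiv y$, each entry of which is at least $u_0\sum_{g\in\Omega}g$. So $A$ is expanding and its cycle labels generate $G$. Each $y[\xi_i]$ is a positive vector, so $\rho(A[\xi_i])=1$. Finally $P_Ay_1\equiv0$ by Cramer's rule, and $R$ is torsion free, so $P_A\in\aaa$. This is the required $\ZZ$-graph, and Theorem~\ref{th:interp} is proved.\qed

\end{document}
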